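\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newcommand{\M}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\ee}{\mathsf e}
\newcommand{\dd}{\mathsf d}
\newcommand{\PP}{\mathsf P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1:}}

\title{Blowup with Unbounded Mass for Elliptic Equations with
Exponential Nonlinearity and Singular Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all blowup limits of unbounded mass for the Liouville equation
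$\Delta u+\lambda He^u=4\pi\sum\alpha_p\delta_p$ with zero boundary values
and non-integer sources, on an arbitrary smooth bounded planar domain. The
limits are exactly the potentials $U$ for which $U_z^2$ is meromorphic, with
at most simple poles at the sources. Their mass lies on a finite graph. Every
such potential is attained, for all small $\lambda$ and in the optimal range
of masses. As a consequence the whole solution set, divided by
$\log(1/\lambda)$, converges in the Hausdorff distance, and the largest mass
of a solution is asymptotic to $\log(1/\lambda)$ times the capacity of a
Strebel graph.
\end{abstract}

{\bf Mathematics Subject Classification: 35J61, 35B44, 30F30}

\smallskip

{\bf Keywords:} Liouville equation, Blowup analysis, Quadratic differentials.

\section{Introduction}

The blowup theory of two dimensional equations with exponential nonlinearity
almost always starts from a bound on the total mass. Under this bound the
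solutions concentrate at finitely many points, and their shape near these
points is known with great precision. Much less is known when the bound is
dropped. In this article we find all the limits of unbounded mass for
\begin{equation}\label{eq}
\Delta u+\lambda H(x)e^u=4\pi\sum_{p\in P}\alpha_p\delta_p
\quad\hbox{in }\Omega,\qquad u=0\quad\hbox{on }\partial\Omega .
\end{equation}
Here $\Omega\subset\mathbb R^2=\mathbb C$ is a smooth bounded domain,
$\lambda>0$, $H\in C^3(\overline\Omega)$ is positive, $P\subset\Omega$ is a
finite set, possibly empty, and $\alpha_p\in\mathbb R^+\setminus\mathbb N$.
Let $G(x,y)=-\frac1{2\pi}\log|x-y|+R(x,y)$ be the Green's function of
$\Omega$. With
$$
v=u+4\pi\sum_p\alpha_pG(\cdot,p),\qquad
h=H\exp\Big(-4\pi\sum_p\alpha_pG(\cdot,p)\Big),
$$
the equation becomes $\Delta v+\lambda he^v=0$, and a solution means a bounded
solution $v$ with zero boundary values. We write
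$$
\rho=\lambda\int_\Omega He^u,\qquad L=\log\frac1\lambda,
$$
and call $\rho$ the mass.

Equation (\ref{eq}) prescribes the curvature of a conformal metric with conic
singularities. It is also the mean field equation for point vortices, and it
governs the bubbling of Chern-Simons and Electroweak vortices. For bounded
$\rho$, concentration and quantization were proved in \cite{BM,LS,BT}. The
profile at a non-integer source was found by
Bartolucci-Chen-Lin-Tarantello \cite{BCLT} and expanded with a sharp error by
Zhang \cite{Z}, and Chen-Lin \cite{CL} computed the degree. Integer sources are
treated in the recent works \cite{CLLW,DWZ}. The bound on $\rho$ does not
follow from the equation, as the following classical result of \cite{NS}
already indicates.

\begin{thm}(Nagasaki-Suzuki)\label{thmNS}
Let $H\equiv1$, $P=\emptyset$, and let $u_i$ solve (\ref{eq}) with
$\lambda_i\to0$. Along a subsequence one of the following holds:
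(i) $\rho_i\to0$ and $u_i\to0$; (ii) $\rho_i\to8\pi k$ and $u_i$ blows up at
exactly $k$ points, which form a critical point of the Kirchhoff-Routh
function; (iii) $\rho_i\to\infty$ and $u_i\to\infty$ everywhere in $\Omega$.
\end{thm}

Alternative (ii) has a well developed converse, also in the presence of
sources \cite{BP,DKM,EGP,E,D}. For alternative (iii) the known profiles are
special ones. Radial solutions on an annulus are studied in \cite{GG}. The
closest earlier result is due to Kowalczyk-Pistoia-Vaira \cite{KPV}. For
$H\equiv1$, $P=\emptyset$ and a doubly connected domain they construct, along
a sequence $\lambda_i\to0$, solutions with mass of order $L_i$ that
concentrate on a closed curve. On a general multiply connected domain there
are solutions with any fixed number of bubbles \cite{DKM}, so (iii) does
occur. To our knowledge, it has not been known which profiles occur or how
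large the mass can be.

For a measure $\mu$ put $U_\mu=\int G(\cdot,y)d\mu(y)$. We call a probability
measure $\mu$ with compact support in $\Omega$ \emph{stationary} if
$$
q_\mu=4(\partial_zU_\mu)^2
$$
agrees almost everywhere with a meromorphic function on $\Omega$ whose poles
are simple and belong to $P$. Let $\M$ be the set of stationary measures. We
shall see that such a measure lives on a finite graph of analytic arcs, and
that $U_\mu$ is the distance to $\partial\Omega$ in the flat metric
$|q_\mu||dz|^2$. Thus $\mu$ is determined by $q_\mu$. Since $q_\mu dz^2$ is
real on $\partial\Omega$, it lies in a finite dimensional space.

Fix $1\le\beta<2$. Our first theorem describes alternative (iii).

\begin{thm}\label{thmA}
Let $u_i$ solve (\ref{eq}) with $\lambda=\lambda_i$ and $\rho_i\to\infty$.
Then there is $\mu\in\M$ such that, along a subsequence,
$$
\frac{u_i}{\rho_i}\to U_\mu\quad\hbox{in }W^{1,\beta}(\Omega),\qquad
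\liminf_{i\to\infty}\frac{L_i}{\rho_i}\ge\max U_\mu .
$$
\end{thm}

Our main theorem is the converse. It needs no nondegeneracy or symmetry, and
no value of $\lambda$ has to be avoided.

\begin{thm}\label{thmB}
Let $\mu\in\M$. Let $\lambda_i\to0$ and let $k_i\to\infty$ be integers with
$$
\liminf_{i\to\infty}\frac{L_i}{8\pi k_i}>\max U_\mu .
$$
Then for all large $i$ equation (\ref{eq}) with $\lambda=\lambda_i$ has a
solution $u_i$ such that $\rho_i-8\pi k_i\to0$ and $u_i/\rho_i\to U_\mu$ in
$W^{1,\beta}(\Omega)$.
\end{thm}

One stationary measure is distinguished. Suppose that $\Omega$ is not simply
connected, or that $P$ has at least two points. By a theorem of Strebel,
recalled in section 5, there is a finite graph $\Gamma_*\supset P$ with two
properties. First, $\Omega\setminus\Gamma_*$ consists of annuli, one along
each component of $\partial\Omega$. Second, the function $W_*$ that equals $1$
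on $\Gamma_*$, vanishes on $\partial\Omega$ and is harmonic in between is a
multiple of the potential of a stationary measure. Put
$\capa\Gamma_*=\int_\Omega|\nabla W_*|^2$. This number depends only on the
conformal type of $(\Omega,P)$.

\begin{thm}\label{thmC}
If $\Omega$ is simply connected and $P$ has at most one point, then
$\M=\emptyset$ and the masses of all solutions are bounded. In every other
case the supremum $\rho_{\max}(\lambda)$ of the masses of the solutions
satisfies
$$
\lim_{\lambda\to0}\frac{\rho_{\max}(\lambda)}{\log(1/\lambda)}=\capa\Gamma_* .
$$
If $\lambda_i\to0$ and $\rho_i/L_i\to\capa\Gamma_*$, then $u_i/L_i\to W_*$ in
$W^{1,\beta}(\Omega)$.
\end{thm}

\begin{cor}\label{corD}
As $\lambda\to0$, the set $\{u/L:\ u\hbox{ solves (\ref{eq})}\}$ converges in
the Hausdorff distance of $W^{1,\beta}(\Omega)$ to
$$
\mathcal W=\{0\}\cup\{tU_\mu:\ \mu\in\M,\ 0\le t\max U_\mu\le1\}.
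$$
\end{cor}

For the annulus $\{1<|z|<b\}$ without sources, $\Gamma_*$ is the circle
$|z|=\sqrt b$ and $\capa\Gamma_*=8\pi/\log b$. For a disc with two sources,
$\Gamma_*$ is the hyperbolic segment joining them. In general $\Gamma_*$ has
junctions, and $\M$ may contain a continuum. For example, let $\Omega$ have
two small holes with harmonic measures $\omega_1,\omega_2$, and let
$f=a_1\omega_1+a_2\omega_2$ with $a_1,a_2$ close to $1$. Replace $f$ by
$a_j-f$ on the component of $\{f>a_j/2\}$ that surrounds the $j$-th hole. The
result is a multiple of a stationary potential, and different ratios
$a_1/a_2$ give different measures.

Stationary measures are known in other settings. They appear as limiting
vorticities in Ginzburg-Landau theory (Sandier-Serfaty \cite{SS}, with
regularity results in \cite{Le,Ro}), and as limits of zeros of Heine-Stieltjes
polynomials (Mart\'inez-Finkelshtein-Rakhmanov \cite{MR}). Theorem \ref{thmA}
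and Lemma \ref{rect} are in the spirit of these works. We also use the
length-area method \cite{St}, the max-min view of equilibrium measures
\cite{Ra}, and the reduction scheme and cluster arguments of \cite{DKM,EGP,D}.

The main difficulty is in Theorem \ref{thmB}. A stationary measure is a
saddle point of the energy, of infinite index and coindex, and it need not be
isolated. We confine $k$ vortices to tubes around its support and show that a
linking argument produces an equilibrium close to the given measure. We then
turn the vortices into bubbles, with estimates that allow $k$ to be as large
as a multiple of $L$. The condition $\alpha_p\notin\mathbb N$, the same as in
\cite{BCLT,Z}, is used only in Lemma \ref{sep}, where it prevents vortices
from collapsing onto a source.

Section 2 contains the proof of Theorem \ref{thmA}, and section 3 studies
stationary measures. Theorem \ref{thmB} is proved in section 4, and Theorem
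\ref{thmC} and Corollary \ref{corD} in section 5. The appendix contains the
reduction.

\section{Proof of Theorem \ref{thmA}}

The letters $C,c$ stand for positive constants independent of $i$, $k$,
$\lambda$ and of the positions of the vortices. For a vector field $X$ we put
$$
K_X(x,y)=X(x)\cdot\nabla_xG(x,y)+X(y)\cdot\nabla_yG(x,y).
$$
Let $\mu_i=\lambda_ihe^{v_i}/\rho_i$, a probability density, and
$U_i=v_i/\rho_i=U_{\mu_i}$.

\subsection{No mass near the boundary}

\begin{lem}\label{bdry}
There is a neighborhood $N$ of $\partial\Omega$ with $\mu_i(N)\to0$.
\end{lem}

\pf{Lemma \ref{bdry}} We have
$\mu_i\nabla v_i=\nabla\mu_i-\mu_i\nabla\log h$. Also $\mu_i\le C$ on
$\partial\Omega$, because $v_i\ge0$. So for $X\in C^1(\overline\Omega)$
vanishing near $P$, an integration by parts gives
\begin{equation}\label{vir}
\iint K_X\,d\mu_id\mu_i=\frac2{\rho_i}\int X\cdot\nabla v_i\,d\mu_i
=O(\rho_i^{-1}).
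\end{equation}
Fix a component of $\partial\Omega$. It bounds a Jordan domain on the Riemann
sphere that contains $\Omega$. Write the Riemann map of this domain as
$e^{-t+\sqrt{-1}s}$. In the coordinates $x=(s,t)$, $y=(s',t')$ its Green's
function is
$$
G_0=\frac1{4\pi}\log\frac{\cosh(t+t')-\cos(s-s')}{\cosh(t-t')-\cos(s-s')} .
$$
Near the chosen component $G-G_0$ is harmonic in $x$, vanishes for $t=0$ and
is $O(t')$. Hence $|\partial_t(G-G_0)|\le Ct'$. Let $X=\chi(t)\partial_t$,
where $\chi$ is nonincreasing, equals $1$ for $t\le\epsilon/2$ and vanishes
for $t\ge\epsilon$. Put $\mathcal P(t)=\sinh t/(\cosh t-\cos(s-s'))$. The
contribution of $G_0$ to $4\pi K_X$ is
$$
(\chi(t)+\chi(t'))\mathcal P(t+t')-(\chi(t)-\chi(t'))\mathcal P(t-t')
\ge(\chi(t)+\chi(t'))\mathcal P(t+t').
$$
If $|x-y|\le s_0$ and $\epsilon\le s_0$, with $s_0$ small, this dominates the
contribution of $G-G_0$. If $|x-y|\ge s_0$ and $t\le\epsilon$, with $\epsilon$
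small, then $\partial_tG(x,y)\ge c\dist(y,\partial\Omega)$ by Hopf's lemma and
Harnack's inequality. So $K_X\ge0$ everywhere, and
$K_X\ge c\mathcal P(t+t')$ for $t,t'<\epsilon/2$. Finally
$$
\mathcal P(t+t')=\sum_{n\in\mathbb Z}e^{-|n|(t+t')}e^{\sqrt{-1}n(s-s')}
$$
is a sum of positive semidefinite kernels, one of which is $1$. Thus
(\ref{vir}) gives $\mu_i(\{t<\epsilon/2\})^2\le C/\rho_i$. $\Box$

\subsection{The limit is stationary}

By Lemma \ref{bdry}, a subsequence of $\mu_i$ converges weakly to a
probability measure $\mu$ with compact support in $\Omega$. Then $U_i$ and
$u_i/\rho_i$ converge to $U=U_\mu$ in $W^{1,\beta}$. Let
$\Pi(z)=\prod_{p}(z-p)$ and
$$
q_i=4(\partial_zU_i)^2-\frac8{\rho_i}\partial_z^2U_i .
$$
The equation gives
$\partial_{\bar z}(\Pi q_i)=2\rho_i^{-1}\Pi\,(\partial_z\log h)\mu_i$. This
tends to $0$ in $L^1$, since $\Pi\,\partial_z\log h$ is bounded. Subtracting a
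Cauchy transform, we get holomorphic functions $f_i$ with $\Pi q_i-f_i\to0$ in
$L^1$. By the Calder\'on-Zygmund inequality $\partial_z^2U_i$ is locally
bounded in weak $L^1$. Therefore $f_i\to\Pi q_\mu$ in $L^{1/2}_{loc}$. The
functions $|f_i-f_j|^{1/2}$ are subharmonic, so $f_i$ converges locally
uniformly. Hence $\mu\in\M$.

In particular $U\in W^{1,3}$ is continuous. For a closed ball
$B\subset\Omega\setminus P$, Jensen's inequality gives
$\rho_i\ge c_B\lambda_i\exp(\rho_i|B|^{-1}\int_BU_i)$. So
$\liminf L_i/\rho_i\ge|B|^{-1}\int_BU$ for every such ball, and the theorem
follows. $\Box$

\section{Stationary measures}

Fix $\mu\in\M$ and write $U=U_\mu$, $q=q_\mu$, $\Gamma=\supp\mu$. Since
$|\nabla U|^2=|q|$, the function $U$ is continuous, belongs to $H^1_0$, and is
locally Lipschitz off $P$. Near $\partial\Omega$ it is harmonic with nonzero
gradient. So the set $\Sigma$ formed by $P$ and the zeros of $q$ is finite.
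The energy of a measure is $E(\nu)=\iint G\,d\nu d\nu=\int|\nabla U_\nu|^2$,
and $\dd$ is the Kantorovich distance between probability measures.

\subsection{Decomposition into leaves}

Off $\Sigma$ there are local coordinates $w=t+\sqrt{-1}s$ with $dw^2=q\,dz^2$.
In them the flat metric $|q||dz|^2$ is $dt^2+ds^2$.

\begin{lem}\label{rect}
The set $\Gamma$ and the level sets of $U$ are finite graphs, and $U$ is
locally constant on $\Gamma$. Up to finitely many curves, $\Omega$ is a
disjoint union of finitely many flat rectangles $\{0<s<b,\ |t|<\ell\}$ that
avoid $\Sigma$. In each of them $U=\ell-|t|$, $\mu=2ds$ on $\{t=0\}$, and the
sides $t=\pm\ell$ lie on $\partial\Omega$.
\end{lem}

\pf{Lemma \ref{rect}} In the coordinate $w$ we have $(U_t-\sqrt{-1}U_s)^2=1$
almost everywhere. So $U$ is locally a function of $t$ with slope $\pm1$, and
it is concave because $U$ is superharmonic. Thus near a point of
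$\Omega\setminus\Sigma$ either $U$ is linear, or
$U=\mathrm{const}-|t|$ and $\mu=2ds$ on $\{t=0\}$.

A point of $\Sigma$ where $q$ has order $n\ge-1$ has a neighborhood made of
$n+2$ flat half-squares $\{0\le t<\epsilon,\ |s|<\epsilon\}$, glued along the
rays $t=0$. On each of them $U$ is a concave function of $t$ with slope
$\pm1$, hence linear if $\epsilon$ is small. The first assertion follows by
compactness.

Along a line $s=\mathrm{const}$ the function $U$ changes at unit rate, and it
has a local maximum where the line meets $\Gamma$. So a descending line never
meets $\Gamma$, and ends on $\partial\Omega$ or at $\Sigma$. An ascending line
ends on $\Gamma$ or at $\Sigma$. Only finitely many lines issue from $\Sigma$.
Cut $\Gamma$ at $\Sigma$, at the endpoints of these lines, and at one point of
each closed curve that remains. The two descending lines from the points of
each resulting open arc sweep out one of the rectangles. Every point outside
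finitely many lines ascends to one of these arcs. $\Box$

\medskip

We call the segments $s=\mathrm{const}$ of the rectangles the \emph{leaves} of
$\mu$. The leaf with midpoint $x\in\Gamma$ is denoted by $\gamma_x$. It has
length $2U(x)$ and both its ends are on $\partial\Omega$. As $U$ is
$1$-Lipschitz for the flat metric, it is the flat distance to
$\partial\Omega$.

\begin{lem}\label{LA}
If $f\in H^1_0(\Omega)$ is locally Lipschitz on $\overline\Omega\setminus P$,
then
$$
\int_\Gamma\frac{(\max_{\gamma_x}|f|)^2}{U(x)}\,d\mu(x)\le\int_\Omega|\nabla f|^2 .
$$
If equality holds, $f$ is a multiple of $U$ on almost every leaf.
\end{lem}

\pf{Lemma \ref{LA}} A function that vanishes at $t=\pm\ell$ satisfies
$\max f^2\le\frac\ell2\int f_t^2dt$, with equality only for multiples of
$\ell-|t|$. Integrate in $s$, and use $d\mu=2ds$ and the conformal invariance
of the Dirichlet integral. $\Box$

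\begin{lem}\label{bigon}
No closed Jordan domain in $\overline\Omega\setminus P$, or in a covering
space of a subdomain of it, is bounded by an arc of a leaf and a smooth arc
transversal to the line field $ds=0$.
\end{lem}

\pf{Lemma \ref{bigon}} Transversality includes that $q\ne0$ on the arc. By the
Poincar\'e-Hopf formula for a disc with two corners, the indices of the line
field would add up to at least $1/2$. But a zero of $q$ of order $n$ has index
$-n/2$, and there are no poles. $\Box$

\subsection{A rigidity property}

Let $\Lambda_a$ be the finitely many components of level sets of $U$ that meet
$\Gamma$. Let $\ell_a$ be the value of $U$ on $\Lambda_a$ and
$m_a=\mu(\Lambda_a)$, so that
$$
E_0:=E(\mu)=\sum_am_a\ell_a .
$$
Let $T_a$ be the component of $\{|U-\ell_a|<3\delta\}$ that contains
$\Lambda_a$. Put $T=\bigcup T_a$, and $\tau=U-\ell_a$ on $\overline T_a$. We
fix $\delta>0$ so small that the sets $\overline T_a$ are disjoint and
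contained in $\Omega$, and that $\overline T_a\setminus\Lambda_a$ meets none of
$\Sigma$, $\Gamma$, $\{\tau=0\}$. Then $T_a\setminus\Lambda_a$ is a finite
union of annuli, each foliated by closed level curves of $\tau$. We call an
annulus \emph{lower} if $\tau<0$ on it.

\begin{prop}\label{rigid}
There is $r_1>0$ with the following property. If $\nu\in\M$ is supported in
$\{|\tau|\le3\delta/2\}$, $\nu(T_a)=m_a$ for all $a$, $\dd(\nu,\mu)\le r_1$
and $E(\nu)\le E_0$, then $\nu=\mu$.
\end{prop}

\pf{Proposition \ref{rigid}} For small $r_1$ the gradient of $U_\nu$ is close
to $\nabla U$ on the curves $\{\tau=-2\delta\}$. So these curves are
transversal to the line field of $\nu$. Let $\gamma$ be a leaf of $\nu$ with
midpoint in $T_a$. We claim that $\max_\gamma U\ge\ell_a$. Otherwise the
midpoint lies in a lower annulus, and $\gamma$ leaves this annulus through the
curve $\tau=-2\delta$ in both directions. An arc of $\gamma$ then cuts off a
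disc from the annulus, contrary to Lemma \ref{bigon} for $\nu$.

Now apply Lemma \ref{LA} to the measure $\nu$ and the function $f=U$:
$$
E_0\ge\sum_a\int_{T_a}\frac{\ell_a^2}{U_\nu}\,d\nu
\ge\sum_a\int_{T_a}(2\ell_a-U_\nu)\,d\nu=2E_0-E(\nu)\ge E_0 .
$$
So equality holds throughout. On almost every leaf of $\nu$, the function $U$
is then a multiple of $U_\nu$ with the same maximum. Hence $U=U_\nu$. $\Box$

\section{Proof of Theorem \ref{thmB}}

We keep the notation of section 3, and constants may now depend on $\mu$.

\subsection{A penalized vortex energy}

Let $k$ be large. In each rectangle of Lemma \ref{rect} choose $n=2bk+O(1)$
leaves $s=b(j-\frac12)/n$, $1\le j\le n$, so that there are $k$ leaves
$\gamma_1,\dots,\gamma_k$ in all. Let $\Lambda_{a(j)}$ contain the midpoint of
$\gamma_j$. Our configuration space is
$$
\CC=\{\xi=(\xi_1,\dots,\xi_k):\ \xi_j\in T_{a(j)}\setminus P,\quad
\xi_j\ne\xi_l\hbox{ for }j\ne l\}.
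$$
Put $\nu_\xi=\frac1k\sum\delta_{\xi_j}$ and $D(\xi)=\dd(\nu_\xi,\mu)$. Note
that $\nu_\xi(T_a)\to m_a$ as $k\to\infty$. We give $\CC$ the metric
$\frac1k\sum|d\xi_j|^2$, for which $D$ is $1$-Lipschitz, and take gradients on
$\CC$ in this metric. The Kirchhoff-Routh function is
$$
\HH(\xi)=\sum_{j\ne l}G(\xi_j,\xi_l)+\sum_jg(\xi_j),\qquad
g(x)=R(x,x)+\frac1{4\pi}\log h(x).
$$
The function $g-\sum_p\frac{\alpha_p}{2\pi}\log|x-p|$ is $C^3$ on
$\overline T$. Let $\vartheta$ be the odd function on $(-3\delta,3\delta)$
with $\vartheta(\tau)=(\tau-2\delta)_+^4/(3\delta-\tau)$ for $\tau\ge0$. Put
$V=\vartheta(\tau)$ on $T$ and
$$
\Phi(\xi)=k^{-2}\HH(\xi)+\int V\,d\nu_\xi .
$$
Thus $V=0$ where $|\tau|\le2\delta$, and $V\to-\infty$ at the outer edge of
each lower annulus. Moving every $\xi_j$ with velocity $X(\xi_j)$ we obtain
\begin{equation}\label{var}
\Big|\frac1{k^2}\sum_{j\ne l}K_X(\xi_j,\xi_l)
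+\int X\cdot\Big(\frac{\nabla g}k+\nabla V\Big)d\nu_\xi\Big|
\le|\nabla\Phi(\xi)|\sup|X| .
\end{equation}
On $\overline T\times\overline T$ we have
\begin{equation}\label{ker}
K_X=-\frac1{2\pi}[x,y]_X+O(\sup|X|),\qquad
[x,y]_X:=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}.
\end{equation}

\subsection{Configurations with small gradient}

Let $\varrho(\xi)$ be the smallest of the numbers $|\xi_j-\xi_l|$, $j\neq l$,
and $\dist(\xi_j,P\cup\partial T)$. Put $S=1+|\nabla\Phi(\xi)|$.

\begin{lem}\label{sep}
For large $k$ we have $\varrho(\xi)\ge c_k/S$ on $\CC$, where $c_k>0$ may
depend on $k$. If $S\le3$, then $\varrho(\xi)\ge k^{-C}$ and
\begin{equation}\label{frost}
\nu_\xi(B(x,r))\le C(r^{1/2}+k^{-1/2})\quad\hbox{for every ball }B(x,r).
\end{equation}
\end{lem}

\pf{Lemma \ref{sep}} In (\ref{var}) take a fixed Lipschitz field that equals
$\nabla U$ for $|\tau|\ge2\delta$ and vanishes for $|\tau|\le\delta$. This
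gives $\int|\nabla V|d\nu_\xi\le CS$, and so
$\dist(\xi_j,\partial T)\ge(CkS)^{-1/2}$.

Given any $X$, choose a smooth $Y$ with $Y=X$ on $P$ and
$\|Y\|_{C^1}\le C\sup|X|$. Applying (\ref{var}) and (\ref{ker}) to $X-Y$ we
find
\begin{equation}\label{master}
\Big|\sum_{j\ne l}[\xi_j,\xi_l]_X-\sum_p\alpha_p\sum_j[\xi_j,p]_X\Big|
\le Ck^2S\sup|X| .
\end{equation}

Fix $p\in P$ and order the points so that $d_j=|\xi_j-p|$ is nondecreasing.
Put $d_{k+1}=1$. Suppose that $d_n$ is small and $d_n\le d_{n+1}/2$. Take
$X(\xi_j)=\xi_j-p$ for $j\le n$, and $X=0$ at the other points and on $P$.
Then (\ref{master}) gives
$$
n|n-1-\alpha_p|\le Ck^2(Sd_n+d_n/d_{n+1}).
$$
Since $\alpha_p\notin\mathbb N$, in all cases
\begin{equation}\label{gap}
d_n\ge ck^{-2}\min(S^{-1},d_{n+1}),\qquad1\le n\le k .
\end{equation}
In particular $d_1\ge c_k/S$.

Next fix an integer $M>2\alpha_p+3$ and take
$X=(x-p)\max(|x-p|,d_M)^{-1/2}$. With $b_j=\max(d_j,d_M)^{-1/2}$ we have
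$[\xi_j,p]_X=b_j$. Also $[\xi_j,\xi_l]_X\ge b_j/2$ for $l<j$, because
$DX\ge b_j/2$ on $B(p,d_j)$. The terms coming from the other sources are
$O(k)$. So (\ref{master}) gives
$$
d_M^{-1/2}\le\sum_j(j-1-\alpha_p)b_j\le Ck^2S .
$$
Together with (\ref{gap}) for $n<M$, this gives $d_1\ge k^{-C}$ when $S\le3$.

Finally let $B(x_0,r)$ contain $n$ of the points, and take
$X=(x-x_0)/\max(|x-x_0|,r)$. This field is the gradient of a convex function,
so $[\cdot,\cdot]_X\ge0$. It is bounded by $1$ and has Lipschitz constant
$1/r$, and $[\cdot,\cdot]_X=1/r$ on the ball. Hence
$$
\frac{n(n-1)}r\le Ck^2S+Ck\min\Big(\frac1r,\ \max_j\frac1{\dist(\xi_j,P)}\Big).
$$
The first entry of the minimum gives (\ref{frost}). The second, with $n\ge2$,
gives the bounds for $|\xi_j-\xi_l|$. $\Box$

\medskip

The next lemma shows that the penalty is not felt at approximate equilibria
close to $\mu$.

\begin{lem}\label{wall}
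There is $r_0>0$ such that, for large $k$ and $D(\xi)\le r_0$,
$$
\nu_\xi(\{|\tau|\ge3\delta/2\})+\int|V|\,d\nu_\xi\le C|\nabla\Phi(\xi)| .
$$
\end{lem}

\pf{Lemma \ref{wall}} For $n\ge-1$ let
$T^n=\{x\in T:|\tau|\ge(\frac32-2^{-n-1})\delta\}$ and
$\theta_n=\nu_\xi(T^n)$. Let $\epsilon>0$ be small. Since
$\theta_{-1}\le Cr_0$, we may assume that $\theta_l\le\epsilon8^{-l}$ for
$l=-1,0,1$. Suppose that this holds for all $l\le n$, where $n\ge1$.

In (\ref{var}) take $X=\chi\nabla U$, where $0\le\chi\le1$, $\chi=1$ on
$T^{n+1}$, $\chi=0$ off $T^n$ and $|\nabla\chi|\le C2^n$. The pairs with both
points in $T^{n-1}$ contribute at most
$C2^n\theta_n\theta_{n-1}\le C\epsilon^232^{-n}$ in absolute value. The other
pairs contribute $2\int X\cdot\nabla U_{\nu'}d\nu_\xi$, where $\nu'$ is the
restriction of $\nu_\xi$ to $T\setminus T^{n-1}$. For $l\le n-2$ the set
$T^l\setminus T^{l+1}$ is at distance at least $c2^{-l}$ from $T^n$. So on
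$T^n$
$$
|\nabla U_{\nu'}-\nabla U|\le Cr_0+C\sum_{l=-1}^{n-2}2^l\theta_l
\le C(r_0+\epsilon).
$$
On $T^0$ we have $|\nabla U|\ge c$ and $|\nabla g|\le C$, and
$X\cdot\nabla V\ge c|V|$ everywhere. For small $\epsilon,r_0$ and large $k$ we
conclude that
$$
\theta_{n+1}+\int|V|\,d\nu_\xi\le C(\epsilon^232^{-n}+|\nabla\Phi|).
$$
If $\epsilon$ is small, this gives $\theta_{n+1}\le\epsilon8^{-n-1}$ as long
as $|\nabla\Phi|\le c8^{-n}$. Apply the last display at the first $n$ for
which this condition fails, or let $n\to\infty$ if $\nabla\Phi=0$. $\Box$

\begin{lem}\label{slope}
For $0<r\le\min(r_0,r_1)$ there is $\sigma>0$ such that, for large $k$,
$$
r/2\le D(\xi)\le r,\quad\Phi(\xi)\le E_0+\sigma
\quad\Longrightarrow\quad|\nabla\Phi(\xi)|\ge\sigma .
$$
\end{lem}

\pf{Lemma \ref{slope}} Otherwise there are configurations with $k\to\infty$,
$\nabla\Phi\to0$, $\limsup\Phi\le E_0$ and $\nu_\xi\to\nu$, where
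$r/2\le\dd(\nu,\mu)\le r$. By Lemma \ref{wall}, $\nu$ is supported in
$\{|\tau|\le3\delta/2\}$, $\nu(T_a)=m_a$ and $\int Vd\nu_\xi\to0$. By Lemma
\ref{sep}, $k^{-2}\sum g(\xi_j)\to0$. Lower semicontinuity now gives
$E(\nu)\le E_0$. In particular $\nu$ has no atoms.

Let $X\in C_c^\infty(\Omega)$ vanish on $P$. We cut it off outside a
neighborhood of $\supp\nu$, so that $X\cdot\nabla V=0$. The kernel $K_X$ is
bounded, and continuous off the diagonal. So (\ref{var}) gives
$\iint K_Xd\nu d\nu=0$. Regard $X$ as a complex function. From
$\partial_{\bar z}\partial_zG(z,x)=-\frac14\delta_x$ we get, for $x\ne y$,
$$
K_X(x,y)=8\,\mathrm{Re}\int\partial_zG(z,x)\,\partial_zG(z,y)\,
\partial_{\bar z}X .
$$
Fubini's theorem applies because $E(\nu)<\infty$. Hence
$\int q_\nu\partial_{\bar z}X=0$. Taking $X=\Pi\varphi$ with
$\varphi\in C_c^\infty(\Omega)$, we see that $\Pi q_\nu$ is holomorphic. So
$\nu\in\M$, and Proposition \ref{rigid} gives $\nu=\mu$, a contradiction.
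$\Box$

\subsection{Linking}

For $0<\eta<\delta$ define two subsets of $\CC$:
$$
A_\eta=\{\xi:\tau(\xi_j)=-\eta\hbox{ for all }j\},\qquad
B=\prod_j\big(\gamma_j\cap\{|t|<3\delta\}\big).
$$
The set $B$ is an open cube with coordinates $t_j$, and
$\tau(\xi_j)=-|t_j|$ on it.

\begin{lem}\label{levels}
As $k\to\infty$ with $\eta$ fixed, we have, uniformly,
$$
\Phi\ge E_0-2\eta+c_0D^2-o(1)\quad\hbox{on }A_\eta,\qquad
k^{-2}\HH\le E_0+o(1)\quad\hbox{on }B,
$$
where $c_0>0$ does not depend on $\eta$.
\end{lem}

\pf{Lemma \ref{levels}} It suffices to consider sequences with
$\nu_\xi\to\nu$. On $A_\eta$ we have $V=0$ and $g$ is bounded, so
$$
\liminf\Phi\ge E(\nu)=E_0+2\int U\,d(\nu-\mu)+E(\nu-\mu)
=E_0-2\eta+E(\nu-\mu).
$$
Testing with Lipschitz functions cut off near $\partial\Omega$ shows that
$E(\nu-\mu)\ge c_0\dd(\nu,\mu)^2$.

Now let $\xi\in B$, and let $s_j\in(0,b)$ be the coordinate of $\gamma_j$ in
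its rectangle. The flat distance from $\xi_j$ to $\xi_l$ is at least
$\min(c,s_j,b-s_j,|s_j-s_l|)$, where the last entry is omitted if the
rectangles differ. It is also at most $C|\xi_j-\xi_l|^{1/2}$, since $q$ has
only simple poles. Hence $k^{-2}\sum_{j\ne l}G(\xi_j,\xi_l)^2\le C$. As $g$ is
bounded above, it follows that $\limsup k^{-2}\HH\le E(\nu)$. For
$f\in C_c^\infty(\Omega)$, convergence of Riemann sums, the Cauchy-Schwarz
inequality and Lemma \ref{LA} give
$$
\int f\,d\nu\le\int_\Gamma\max_{\gamma_x}|f|\,d\mu(x)
\le E_0^{1/2}\|\nabla f\|_{L^2}.
$$
So $E(\nu)\le E_0$. $\Box$

\begin{prop}\label{crit}
Let $0<r\le\min(r_0,r_1)$. For large $k$ and every $\Psi\in C^2(\CC)$ with
$|\Psi|+|\nabla\Psi|\le k^{-2}$, the function $\tilde\Phi=\Phi+\Psi$ has a
critical point $\xi$ with $D(\xi)\le r$. Moreover $|\tau(\xi_j)|<3\delta/2$
for all $j$.
\end{prop}

\pf{Proposition \ref{crit}} At a critical point $|\nabla\Phi|\le k^{-2}$, so
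the last statement follows from Lemma \ref{wall}. Suppose that there is no
critical point in $\{D\le r\}$. By Lemma \ref{sep} the set
$\{|\nabla\Phi|\le2\}$ is compact. Hence $|\nabla\tilde\Phi|\ge\sigma'>0$ on
$\{D\le r\}$, where $\sigma'$ may depend on $k$ and $\Psi$.

Take $\sigma$ from Lemma \ref{slope} and fix
$\eta<\min(\delta,\frac16,\frac\sigma2,\frac{\sigma r}{16},\frac{c_0r^2}{16})$.
Since $V\le0$ on the leaves that form $B$, Lemma \ref{levels} gives for large
$k$
\begin{equation}\label{lev}
\tilde\Phi\le E_0+\eta\quad\hbox{on }B,\qquad
\tilde\Phi\ge E_0-3\eta+c_0D^2\quad\hbox{on }A_\eta .
\end{equation}
Also $\tilde\Phi\to-\infty$ uniformly at the boundary of $B$. Choose a closed
concentric cube $B'\subset B$, with half-side larger than $2\delta$, such that
$\tilde\Phi<E_0-1$ on $\partial B'$. Consider the flow
$$
\dot\xi=-\zeta(\tilde\Phi)\frac{\nabla\tilde\Phi}{1+|\nabla\tilde\Phi|},
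$$
where $0\le\zeta\le1$ is smooth, vanishes below $E_0-1$ and equals $1$ above
$E_0-\frac12$. It fixes $\partial B'$. It exists for all positive times.
Indeed, if $\varrho\to0$ in finite time, the trajectory has finite length and
$\int|d\xi|/\varrho=\infty$ along it. By Lemma \ref{sep} this forces
$\tilde\Phi\to-\infty$, which the cutoff $\zeta$ excludes.

We claim that at each time $\mathsf t$ the image of $B'$ meets $A_\eta$. For
each $j$, lift the $j$-th coordinate of the flow, which is a map on the
contractible set $[0,\mathsf t]\times B'$, to the universal cover of
$T_{a(j)}\setminus P$. At time $0$ it runs along a lift of a segment of
$\gamma_j$. Let $N_j$ be the component of the lift of $\{\tau<0\}$ that
contains the half $t<0$ of this segment. The half $t>0$ is not in $N_j$.
Otherwise the part $|t|\le2\delta$ of the segment and an arc of the level
curve $\tau=-2\delta$ in $N_j$ would bound a disc, contrary to Lemma
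\ref{bigon}. Define a continuous function $f_j$ on the cover by
$f_j=\tau+\eta$ on $N_j$ and $f_j=\eta$ elsewhere. Composed with the lifted
flow at time $\mathsf t$, it is negative on one face $t_j=\mathrm{const}$ of
$B'$ and positive on the opposite face. By the Poincar\'e-Miranda theorem
these $k$ functions have a common zero. This proves the claim.

Consider a trajectory that starts in $B'$ and lies in $A_\eta$ at time
$\mathsf t$. By (\ref{lev}), $\tilde\Phi$ stays in $[E_0-3\eta,E_0+\eta]$ up to
that time, and $D<r/2$ at the endpoint. By Lemma \ref{slope}, a passage from
$D=r$ to $D=r/2$ would lower $\tilde\Phi$ by at least $\sigma r/4>4\eta$. So
$D\le r$ on the whole trajectory. But then
$4\eta\ge\mathsf t\sigma'^2/(1+\sigma')$, which is false for large
$\mathsf t$. $\Box$

\begin{rem}
With $\Psi=0$, Proposition \ref{crit} shows that every stationary measure is a
limit of empirical measures of critical points of the Kirchhoff-Routh
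function.
\end{rem}

\subsection{From vortices to solutions}

The following form of the Lyapunov-Schmidt reduction is proved in the
appendix. Its point is the uniformity in $k$.

\begin{prop}\label{red}
Fix $\kappa\in(0,1)$ and $C_0\ge2$. Let $k$ be large, $k\le L/\kappa$ and
$d=k^{-C_0}$. Let $\mathcal O$ be the set of $\xi\in T^k$ such that, for all
$j\ne l$,
$$
|\xi_j-\xi_l|>kd,\qquad\dist(\xi_j,P)>kd,\qquad
8\pi\sum_{n\ne j}G(\xi_j,\xi_n)<(1-\kappa)L .
$$
There is $F\in C^2(\mathcal O)$ with $|F-\HH|+|\nabla(F-\HH)|\le e^{-cL}$,
such that each critical point $\xi$ of $F$ yields a solution of (\ref{eq})
with
$$
\Big|\int f\lambda He^u-8\pi\sum_jf(\xi_j)\Big|\le e^{-cL}\|f\|_{C^1}
\quad\hbox{for all }f\in C^1(\overline\Omega).
$$
\end{prop}

We now finish the proof of Theorem \ref{thmB}, and drop the index $i$. Choose
$\kappa>0$ such that, for large $i$, $k\le L/\kappa$ and
$8\pi k(\max U+\kappa)\le(1-2\kappa)L$. Suppose that $|\nabla\Phi(\xi)|\le1$
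and $D(\xi)\le r$. By Lemma \ref{sep}, $\varrho(\xi)>3kd$ for a suitable
$C_0$. Split $G=\min(G,N)+(G-N)_+$. The first part is Lipschitz on
$\overline T\times\overline T$, and the second is controlled by Lemma
\ref{sep}. We get
$$
\frac1k\sum_{l\ne j}G(\xi_j,\xi_l)\le U(\xi_j)+C_Nr+Ce^{-\pi N}
+Ck^{-1/2}\log k\le\max U+\kappa,
$$
if we take $N$ large, then $r$ small, and then $k$ large.

Let $\chi$ be a product of smooth cutoffs of the quantities that define
$\mathcal O$. We can arrange that $\chi$ is supported in $\mathcal O$, that
$|\nabla\chi|\le L^C$, and that $\chi=1$ near all the configurations just
considered. For large $i$ the function $\Psi=k^{-2}\chi(F-\HH)$ is admissible
in Proposition \ref{crit}. Near the critical point $\xi$ given by that
proposition, $\chi=1$ and $V(\xi_j)=0$, so that $\Phi+\Psi=k^{-2}F$. Thus
$\xi$ yields a solution. Letting $r\to0$ slowly as $i\to\infty$, we obtain
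$\rho_i-8\pi k_i\to0$ and $\lambda_iHe^{u_i}/\rho_i\to\mu$ weakly. This
implies $u_i/\rho_i\to U$ in $W^{1,\beta}$. $\Box$

\section{Proofs of Theorem \ref{thmC} and Corollary \ref{corD}}

\pf{Theorem \ref{thmC}} Let $\Omega$ be simply connected, with at most one
source. A leaf of a stationary measure would cut $\Omega$ into two discs, one
of them free of sources. Since $\partial\Omega$ is transversal to the line
field, this contradicts Lemma \ref{bigon}. So $\M=\emptyset$, and the masses
are bounded by Theorem \ref{thmA}.

For an annulus without sources $\Gamma_*$ is the core curve. In the remaining
cases we use the following result \cite[Theorem 21.1]{St}. On a compact Riemann
surface with finitely many punctures, let disjoint simple closed curves be
given, no two homotopic and none homotopic to a point or a puncture. Assign a
positive height to each. Then there is a unique integrable holomorphic
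quadratic differential whose regular trajectories are closed and fill flat
cylinders with these homotopy types and heights.

Apply this to the double of $\Omega\setminus P$ and the components of
$\partial\Omega$, with all heights equal to $2$. By uniqueness the
differential is symmetric, and the boundary curves are the middle curves of
the cylinders. Let $\Gamma_*$ be the complement of the cylinders in $\Omega$,
and $W_*$ the flat distance to $\partial\Omega$. Then $W_*$ is harmonic off
$\Gamma_*$ and takes its maximum value $1$ on $\Gamma_*$, so it is
superharmonic. Also $(\partial_zW_*)^2$ is a constant multiple of the
differential. Hence $W_*/\capa\Gamma_*=U_{\mu_*}$ for some $\mu_*\in\M$.

Let $\nu\in\M$. Every leaf of $\nu$ meets $\Gamma_*$. Otherwise it would lie
in one annulus and cut off a disc from it, contrary to Lemma \ref{bigon}.
Lemma \ref{LA} for $\nu$ and $f=W_*$ now gives
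$$
\capa\Gamma_*\ge\int\frac{d\nu}{U_\nu}\ge\frac1{\max U_\nu}.
$$
If the two ends are equal, then $W_*=U_\nu/\max U_\nu$, that is, $\nu=\mu_*$.
Together with Theorem \ref{thmA}, this proves
$\limsup\rho_{\max}/L\le\capa\Gamma_*$ and the last statement of the theorem.
The opposite inequality follows from Theorem \ref{thmB} with $\mu=\mu_*$ and
$k=\lfloor(1-\epsilon)L\capa\Gamma_*/8\pi\rfloor$. $\Box$

\medskip

\pf{Corollary \ref{corD}} Let $u_i$ be solutions with $\lambda_i\to0$. By
Theorem \ref{thmC}, $\rho_i/L_i$ is bounded. Along a subsequence, either
$\rho_i/L_i\to0$ and then $u_i/L_i\to0$, or Theorem \ref{thmA} shows that
$u_i/L_i$ converges to an element of $\mathcal W$.

Conversely, the set of limits of families $u_\lambda/L$, defined for all small
$\lambda$, is closed. It contains $0$, the limit for the minimal solutions. By
Theorem \ref{thmB} with $k=\lfloor tL/8\pi\rfloor$, it contains $tU_\mu$
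whenever $0<t\max U_\mu<1$. So it equals $\mathcal W$. By the first paragraph
and a diagonal argument $\mathcal W$ is compact, and Hausdorff convergence
follows. $\Box$

\section{Appendix}

Here we prove Proposition \ref{red}. The symbol $\ee$ denotes any quantity
bounded in absolute value by $e^{-cL}$, where $c>0$ may decrease from line to
line. Since $k\le CL$, such a quantity absorbs powers of $k$, $L$ and $1/d$.
We write $\|\psi\|=\|\nabla\psi\|_{L^2}$, and $\PP f$ for $f$ minus the
harmonic extension of its boundary values.

\medskip

\noindent{\bf Step 1: The approximate solution.} For $\xi\in\mathcal O$ let
$B_j=B(\xi_j,d)$ and
$$
\Theta_j(x)=\log h(x)+8\pi R(x,\xi_j)+8\pi\sum_{l\ne j}G(x,\xi_l),\qquad
8\epsilon_j^2=\lambda e^{\Theta_j(\xi_j)} .
$$
Then $e^{-L}\le\epsilon_j\le e^{-cL}$, $|\nabla\Theta_j|\le C/d$ on $B_j$, and
$|\partial_\xi\log\epsilon_j|\le L^C$. With $y=x-\xi_j$ and $n=1,2$ put
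$$
w_j=\frac{8\epsilon_j^2}{(\epsilon_j^2+|y|^2)^2},\qquad
Z_{j0}=\frac{\epsilon_j^2-|y|^2}{\epsilon_j^2+|y|^2},\qquad
Z_{jn}=\frac{2\epsilon_jy_n}{\epsilon_j^2+|y|^2}.
$$
The metric $\frac12w_j|dx|^2$ is that of the unit sphere, and
$Z_{j0},Z_{j1},Z_{j2}$ are its coordinate functions. So
$-\Delta Z_{jn}=w_jZ_{jn}$ and
$\int_{\mathbb R^2}w_jZ_{jn}Z_{jm}=\frac{8\pi}3\delta_{nm}$. Let
$$
v_0=\sum_j\PP\log w_j,\qquad\omega=1+\sum_jw_j .
$$
We have
$\PP\log w_j=-2\log(\epsilon_j^2+|y|^2)+8\pi R(x,\xi_j)+\ee$ in $C^1$. On
$B_j$ this gives
$\lambda he^{v_0}=w_j\exp(\Theta_j(x)-\Theta_j(\xi_j)+\ee)$, and $w_j=\ee$ for
$|y|\ge\epsilon_j^{1/4}$. Outside the balls $B_j$ the maximum principle gives
$v_0\le(1-\kappa)L+C\log k$. Hence
\begin{equation}\label{err}
\Big|\lambda he^{v_0}-\sum_jw_j\Big|\le\ee\,\omega\quad\hbox{in }\Omega .
\end{equation}
For $\psi\in H^1_0$ we have
$|\int w_j\psi|\le\|\PP\log w_j\|\,\|\psi\|\le C\sqrt L\|\psi\|$. The Sobolev
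and Moser inequalities on the sphere then give, for $1\le m<\infty$,
\begin{equation}\label{sob}
\|\psi\|_{L^m(\omega)}\le C_mL^C\|\psi\|,\qquad
\int e^{m|\psi|}\omega\le C_mk\quad\hbox{if }\sqrt L\|\psi\|\le1 .
\end{equation}

\noindent{\bf Step 2: The linear problem.} Let
$\mathcal L=-\Delta-\sum w_j$. We claim that for $f\in H^{-1}$ there are
unique $\phi\in H^1_0$ and $\mathbf c=(c_{jn})$, $n=1,2$, with
\begin{equation}\label{lin}
\mathcal L\phi=f+\sum c_{jn}w_jZ_{jn},\qquad
\int w_jZ_{jn}\phi=0\quad(n=1,2),
\end{equation}
and that $\|\phi\|+|\mathbf c|\le L^C\|f\|_{H^{-1}}$. By the Fredholm
alternative it is enough to prove the estimate.

The eigenvalues of $-\Delta$ with weight $w_j$ on the sphere are
$0,1,3,\dots$ Given $\psi\in H^1_0$, extend $\psi|_{B_j}$ to the plane by
inversion in $\partial B_j$. This doubles its Dirichlet integral, and the
exterior of $B_j$ contributes only $\ee$ terms to the weighted integrals.
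Expanding in spherical harmonics and summing over $j$, we get
\begin{equation}\label{spec}
\sum_j\int w_j\psi^2\le\Big(\frac23+\ee\Big)\|\psi\|^2
+\frac1{8\pi}\sum_j\Big(\int w_j\psi\Big)^2
+C\sum_j\sum_{n=0}^2\Big(\int w_jZ_{jn}\psi\Big)^2 .
\end{equation}
Let $Y_j=\PP(1+Z_{j0})$. Then $\mathcal LY_j=-w_j+\ee\,\omega$, and
$\mathcal L\PP Z_{jn}=\ee\,\omega$ for $n=1,2$. Put
$N=\|f\|_{H^{-1}}+e^{-cL}(\|\phi\|+|\mathbf c|)$ with $c$ small. Testing
(\ref{lin}) with $\PP Z_{jn}$ and with $Y_j$ gives
$$
|\mathbf c|+\Big|\int w_j\phi\Big|\le L^CN .
$$
Let $a_j=\frac3{8\pi}\int w_jZ_{j0}\phi$, $\psi=\phi-\sum a_jY_j$ and
$b_j=\int w_j\psi$. Then $\int w_jZ_{jn}\psi=\ee\|\phi\|$ for $n=0,1,2$, and
$b_j=-8\pi a_j+O(L^CN)$. Moreover $\mathcal L\psi-\sum a_jw_j$ has $H^{-1}$
norm at most $L^CN$. Testing with $\psi$ and using $|b_j|\le L^C\|\psi\|$, we
obtain
$$
\|\psi\|^2-\sum_j\int w_j\psi^2=-\frac1{8\pi}\sum_jb_j^2+O(L^CN\|\psi\|).
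$$
By (\ref{spec}), $\|\psi\|\le L^CN$. The same bound follows for $b_j$, for
$a_j$ and then for $\|\phi\|$. Absorbing the exponentially small part of $N$
proves the claim.

\medskip

\noindent{\bf Step 3: The nonlinear problem.} We look for $v=v_0+\phi$ with
\begin{equation}\label{proj}
-\Delta v-\lambda he^v=\sum c_{jn}w_jZ_{jn},\qquad
\int w_jZ_{jn}\phi=0\quad(n=1,2).
\end{equation}
This is (\ref{lin}) with
$f=(\lambda he^{v_0}-\sum w_j)e^\phi+\sum w_j(e^\phi-1-\phi)$. By
(\ref{err}), (\ref{sob}) and Step 2, the contraction principle applies in a
ball $\|\phi\|\le e^{-cL}$. It gives a solution with
$\|\phi\|+|\mathbf c|=\ee$, which is $C^2$ in $\xi$ by the implicit function
theorem. Also $\|\lambda he^v-\sum w_j\|_{L^1}=\ee$. This implies the last
estimate in Proposition \ref{red}.

Let $I(\xi)=\frac12\|v\|^2-\lambda\int he^v$. Then
$I=\frac12\sum\int w_jv_0-8\pi k+\ee$. On $B_j$ we have
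$v_0=-2\log(\epsilon_j^2+|y|^2)+\Theta_j-\log h+\ee$. Therefore
$$
\int w_jv_0=8\pi\big(2L-\Theta_j(\xi_j)-\log h(\xi_j)+2\log8-2\big)+\ee .
$$
Since $\sum_j(\Theta_j+\log h)(\xi_j)=8\pi\HH$, we get
$I=I_0-32\pi^2\HH+\ee$, where $I_0$ depends only on $k$ and $\lambda$. We put
$F=(I_0-I)/(32\pi^2)$.

\medskip

\noindent{\bf Step 4: The gradient.} Let $\tilde c_{jn}=c_{jn}/\epsilon_j$,
and let $\partial$ be the derivative in the $m$-th coordinate of $\xi_l$. By
(\ref{proj}), $\partial I=\sum c_{jn}\int w_jZ_{jn}\,\partial v$. We have
$\partial v_0=2Z_{lm}/\epsilon_l+O(L^C)$. Differentiating the constraint gives
$$
\int w_jZ_{jn}\,\partial\phi=-\int\partial(w_jZ_{jn})\,\phi
=\ee\,(1+\delta_{jl}/\epsilon_l).
$$
Hence
\begin{equation}\label{dI}
\partial I=\frac{16\pi}3\tilde c_{lm}+\ee\,|\tilde{\mathbf c}| .
\end{equation}
So $\nabla F=0$ implies $\mathbf c=0$, and then $v$ is a solution.

To compute $\tilde c_{lm}$, multiply (\ref{proj}) by $\partial_{x_m}v$ and
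integrate over the ball $B'=B(\xi_l,d/2)$, with outer normal $\mathbf n$. By
interior estimates, $v=8\pi\sum_jG(\cdot,\xi_j)+\ee$ in $C^1$ near
$\partial B'$. So the left side equals
\begin{align*}
&\int_{\partial B'}\Big(\frac12|\nabla v|^2\mathbf n_m
-\partial_{\mathbf n}v\,\partial_{x_m}v-\lambda he^v\mathbf n_m\Big)
+\int_{B'}\lambda he^v\partial_{x_m}\log h\\
&\qquad=8\pi\partial_{x_m}\Theta_l(\xi_l)+\ee=32\pi^2\partial\HH+\ee .
\end{align*}
On $B'$ we have
$\partial_{x_m}v=-2Z_{lm}/\epsilon_l+O(L^C)+\partial_{x_m}\phi$, and
$\|w_l\|_{L^2}\le C/\epsilon_l$. So the right side equals
$-\frac{16\pi}3\tilde c_{lm}+\ee|\tilde{\mathbf c}|$. Since
$|\partial\HH|\le L^C$, we find $|\tilde{\mathbf c}|\le L^C$. Then (\ref{dI})
gives $\partial F=\partial\HH+\ee$, which completes the proof. $\Box$

\begin{thebibliography}{99}
\small

\bibitem{BP} S. Baraket, F. Pacard, Construction of singular limits for a
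semilinear elliptic equation in dimension 2, Calc. Var. PDE 6 (1998), 1--38.

\bibitem{BCLT} D. Bartolucci, C.-C. Chen, C.-S. Lin, G. Tarantello, Profile of
blow-up solutions to mean field equations with singular data, Comm. PDE 29
(2004), 1241--1265.

\bibitem{BT} D. Bartolucci, G. Tarantello, Liouville type equations with
singular data and their applications to periodic multivortices for the
electroweak theory, Comm. Math. Phys. 229 (2002), 3--47.

\bibitem{BM} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for
solutions of $-\Delta u=V(x)e^u$ in two dimensions, Comm. PDE 16 (1991),
1223--1253.

\bibitem{CL} C.-C. Chen, C.-S. Lin, Mean field equation of Liouville type with
singular data: topological degree, Comm. Pure Appl. Math. 68 (2015), 887--947.

\bibitem{CLLW} Z. Chen, H. Li, T. Li, J. Wei, On the classification of blow-up
solutions of a singular Liouville equation on the disk, arXiv:2603.28302.

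\bibitem{D} T. D'Aprile, Multiple blow-up solutions for the Liouville equation
with singular data, Comm. PDE 38 (2013), 1409--1436.

\bibitem{DWZ} T. D'Aprile, J. Wei, L. Zhang, Higher-order criteria and
sharpness for blow-up at quantized singularities in Liouville equations,
arXiv:2610.10968.

\bibitem{DKM} M. del Pino, M. Kowalczyk, M. Musso, Singular limits in
Liouville-type equations, Calc. Var. PDE 24 (2005), 47--81.

\bibitem{E} P. Esposito, Blowup solutions for a Liouville equation with
singular data, SIAM J. Math. Anal. 36 (2005), 1310--1345.

\bibitem{EGP} P. Esposito, M. Grossi, A. Pistoia, On the existence of
blowing-up solutions for a mean field equation, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire 22 (2005), 227--257.

\bibitem{GG} F. Gladiali, M. Grossi, Singular limit of radial solutions in an
annulus, Asymptot. Anal. 55 (2007), 73--83.

\bibitem{KPV} M. Kowalczyk, A. Pistoia, G. Vaira, Maximal solution of the
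Liouville equation in doubly connected domains, J. Funct. Anal. 277 (2019),
2997--3050.

\bibitem{Le} N. Q. Le, Regularity and nonexistence results for some
free-interface problems related to Ginzburg-Landau vortices, Interfaces Free
Bound. 11 (2009), 139--152.

\bibitem{LS} Y. Y. Li, I. Shafrir, Blow-up analysis for solutions of
$-\Delta u=Ve^u$ in dimension two, Indiana Univ. Math. J. 43 (1994),
1255--1270.

\bibitem{MR} A. Mart\'inez-Finkelshtein, E. A. Rakhmanov, Critical measures,
quadratic differentials, and weak limits of zeros of Stieltjes polynomials,
Comm. Math. Phys. 302 (2011), 53--111.

\bibitem{NS} K. Nagasaki, T. Suzuki, Asymptotic analysis for two-dimensional
elliptic eigenvalue problems with exponentially dominated nonlinearities,
Asymptotic Anal. 3 (1990), 173--188.

\bibitem{Ra} E. A. Rakhmanov, Orthogonal polynomials and $S$-curves, Contemp.
Math. 578 (2012), 195--239.

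\bibitem{Ro} R. Rodiac, Description of limiting vorticities for the magnetic 2D
Ginzburg-Landau equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 36
(2019), 783--809.

\bibitem{SS} E. Sandier, S. Serfaty, Limiting vorticities for the
Ginzburg-Landau equations, Duke Math. J. 117 (2003), 403--446.

\bibitem{St} K. Strebel, Quadratic Differentials, Springer, Berlin, 1984.

\bibitem{Z} L. Zhang, Asymptotic behavior of blowup solutions for elliptic
equations with exponential nonlinearity and singular data, Commun. Contemp.
Math. 11 (2009), 395--411.

\end{thebibliography}

\end{document}
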